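\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{model}{Model}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\TD}{\mathrm{TD}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\bm{\rho}}
\newcommand{\bs}{\bm{\sigma}}

\title{Minimax Estimation of Unitarily Invariant Properties\\ of Several Quantum States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the number of copies needed to estimate any function of $k$ unknown quantum states that is continuous in trace norm and invariant under a common change of basis. Up to an arbitrarily small additive term, the minimax error from $n$ copies is half the modulus of continuity of the function in \emph{operator norm}, evaluated at a scale between $c/(\sqrt n\log^2 n)$ and $C/\sqrt n$. The result holds in every dimension, one measurement serves all functions, and neither end of the range can be improved. This is a quantum counterpart of Valiant's canonical testing theorem for distributions. The lower bound rests on matching the mixed moments of noncommuting matrices. The upper bound rests on learning states of arbitrary rank, up to a common unitary, in Ky Fan norm. We also show that testing unitary equivalence of pairs of $d$-dimensional states requires $\Omega(d^2)$ copies, as many as tomography.
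\end{abstract}

\tableofcontents

\section{Introduction}

Many of the basic quantities of quantum information do not depend on a choice of basis. Entropy and rank are examples for one state. Trace distance, fidelity, Holevo information and the optimal discrimination probability are examples for several. Tomography recovers the states themselves to constant accuracy from $O(d^2)$ copies in dimension $d$ \cite{OW16,HHJWY}, and a central question in quantum property testing is which of their properties can be obtained from fewer \cite{MdW,OW15}.

This paper answers that question, at fixed accuracy and up to a logarithmic factor, for all continuous invariant functions at once.

\begin{model}
(i) Let $\cS$ be the set of $k$-tuples $\br=(\rho_1,\ldots,\rho_k)$ of density matrices on $\C^d$. We may perform any measurement on
\[
\br^{\otimes n}:=\rho_1^{\otimes n}\otimes\cdots\otimes\rho_k^{\otimes n}.
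\]
The target is a bounded function $\Phi:\cS\to\mathbb R$ that is \emph{invariant}, meaning that $\Phi(U\br U^*)=\Phi(\br)$ for every unitary $U$, where $U\br U^*=(U\rho_rU^*)_{r\le k}$. The minimax error $R_n(\Phi)$ is the infimum of all $u$ for which some estimator satisfies $|\hat\Phi-\Phi(\br)|\le u$ with probability at least $2/3$, for every $\br\in\cS$.
\end{model}

The classical version of the problem concerns functions of one or two distributions that are invariant under relabeling. It was solved, up to subpolynomial factors, by Valiant \cite{Val}. In the quantum setting, nearly sharp results are now available for the spectrum and for many functionals $\Tr f(\rho)$ of one state, and through them for the trace distance and fidelity \cite{Wang,BST,LT}. To our knowledge, no general characterization was known, even for $k=1$.

Two difficulties stand in the way. For $k\ge2$ there is no list of eigenvalues to work with. A tuple typically has no proper invariant subspace, and it is described by its mixed moments $\Tr(\rho_{r_1}\cdots\rho_{r_\ell})$, of which there are exponentially many. Moreover, an optimal estimator may have far fewer than $d$ copies, so it cannot locate even the leading eigenvectors. Nevertheless the answer has a simple form.

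\begin{model}
(ii) For a tuple of matrices, let $\|\bm A\|=\max_r\|A_r\|$ and $\|\bm A\|_1=\max_r\|A_r\|_1$ be the operator and trace norms. The two moduli of continuity of $\Phi$ on $\cS$ are
\[
\omega_\infty(\tau)=\sup_{\|\br-\bs\|\le\tau}|\Phi(\br)-\Phi(\bs)|,\qquad
\omega_1(\eps)=\sup_{\|\br-\bs\|_1\le\eps}|\Phi(\br)-\Phi(\bs)|.
\]
\end{model}

We prove that, with constants $c,C$ depending only on $k$ and $\eps$,
\[
\frac12\,\omega_\infty\Big(\frac{c}{\sqrt n\log^2n}\Big)-\omega_1(\eps)\ \le\ R_n(\Phi)\ \le\ \frac12\,\omega_\infty\Big(\frac{C}{\sqrt n}\Big)+\omega_1(\eps).
\]
The statistical problem is thereby reduced to a deterministic question about $\Phi$.

\subsection{Motivation from property testing}

Let $\mathcal P\subset\cS$ be closed under simultaneous conjugation. It might consist of the tuples of low rank, the commuting tuples, or the tuples equivalent to a given one. Tolerant testing of $\mathcal P$ amounts to estimating
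\[
\Phi(\br)=\inf_{\bs\in\mathcal P}\|\br-\bs\|_1,
\]
which is invariant and has $\omega_1(\eps)\le\eps$. The trace distance, the fidelity and the Holevo information of $k$ equiprobable states also satisfy $\omega_1(\eps)\to0$ as $\eps\to0$, uniformly in $d$; for the last of these see \cite{AF}. In all these cases the term $\omega_1(\eps)$ can be made as small as desired at the cost of a constant factor in $n$.

\subsection{Related Work}

The closest antecedent is the work of Valiant \cite{Val}. He showed that distributions with the same heavy elements and nearly equal moments cannot be told apart, that the moments of the light elements can be matched by moving little mass, and that a single tester is therefore nearly optimal. We follow this plan, although each step needs a different proof for noncommuting states. The use of Chebyshev-type estimates in moment matching is familiar from Wu and Yang \cite{WY}. Minimax risks were expressed through a modulus of continuity by Donoho and Liu \cite{DL}.

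For one quantum state, O'Donnell and Wright \cite{OW15,OW16} obtained tight bounds for mixedness testing and showed that the $j$ largest eigenvalues can be learned from $O(j^2/\eps^2)$ copies. Nearly quadratic lower bounds for spectrum estimation were proved in 2026 by Fanizza, O'Donnell and Wadhwa \cite{FOW}, who combine moment matching with Jucys--Murphy elements, by Lee and Jo \cite{LJ}, and by Wang \cite{Wang}. Wang's master theorem, the most general of these results, gives lower bounds for functionals $\Tr f(\rho)$. Improving on \cite{PSTW26}, Bakshi, Singh and Tan \cite{BST} matched Wang's bound for the spectrum, which is of order $d^2/\log^4d$ at constant accuracy. For the functionals they treat, \cite{Wang,BST} give a much finer dependence on the accuracy than we do. Our results apply to arbitrary invariant functions of any fixed number of states.

For several states of rank at most $j$, Lowe and Tan \cite{LT} estimate continuous invariant functions from $O(j^2)$ copies by applying tomography after a dimension-reducing channel, which also appears in \cite{YSM}. They leave open the robustness of this procedure when the rank is only approximately small. Our measurement combines their channel with the purification-based tomography of \cite{TWZ,PSTW25}. What is new is its analysis for states of arbitrary rank.

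\subsection{Outline of paper}

Section~\ref{sec:main} states the results, shows that they are sharp, and specializes them to one state. Section~\ref{sec:ex} works out examples. Section~\ref{sec:back} collects facts about the symmetric group and Gaussian matrices. The proofs are in Section~\ref{sec:proofs} and Appendix~\ref{app:equiv}.

\textit{Notations.} We write $N=kn$ and $[N]=\{1,\ldots,N\}$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. The Ky Fan norm $\|\cdot\|_{(j)}$ is the sum of the $j$ largest singular values, and
\[
\dist_j(\bm A,\bm B)=\min_U\max_r\|A_r-UB_rU^*\|_{(j)}.
\]
Direct sums of tuples are taken componentwise, and a tuple is called positive if its members are positive semidefinite. A word $w=w_1\cdots w_\ell$ has letters in $[k]$, length $|w|=\ell$ and reversal $w^*$. From now on, $c,C,c_0,C_0,\ldots$ denote positive absolute constants, and $c,C$ may change from line to line.

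\section{Model and main results}\label{sec:main}

Throughout, $d,k\ge1$, $n\ge2$ and $0<\eps<1$.

\subsection{Main results}

The mixed moments of a tuple $\bm A$ are $\mu_{\bm A}(w)=\Tr(A_{w_1}\cdots A_{w_\ell})$. For states they are also known as Bargmann invariants \cite{OBG}. The advantage with which two tuples can be distinguished in an unknown basis is
\[
\TD_n(\br,\bs)=\frac12\Big\|\int\big[(U\br U^*)^{\otimes n}-(U\bs U^*)^{\otimes n}\big]\,dU\Big\|_1,
\]
where $dU$ is Haar measure. The first lemma bounds this quantity through mixed moments. Its only structural hypothesis is that one of the tuples contains a maximally mixed block.

\begin{lem}[Comparison]\label{lem:compare}
Let $\br,\bs\in\cS$. Suppose that $\rho_r=X_r\oplus(\gamma/m)I_m$ for all $r$, where $\gamma>0$ and $m\ge14k^{3/2}\sqrt n$. If
\[
\Delta:=\sum_{\ell\ge2}\Big(\frac{2N}{\gamma^2}\Big)^{\ell}\max_{|w|=\ell}|\mu_{\br}(w)-\mu_{\bs}(w)|^2\le10^{-6},
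\]
then $\TD_n(\br,\bs)\le1/100$.
\end{lem}

A \emph{moment sequence} is a complex function on nonempty words that is invariant under cyclic shifts. The second lemma cancels any discrepancy in the low moments by using blocks of small trace.

\begin{lem}[Matching]\label{lem:match}
Let $L\ge2$ be an integer and let $b\ge4k$. Let $\nu$ be a moment sequence that vanishes on single letters and satisfies $\nu(w^*)=\overline{\nu(w)}$ and $|\nu(w)|\le M$. Then there are positive tuples $\bm B,\bm B'$ of operator norm at most $4bL^2$ such that
\[
\mu_{\bm B'}(w)-\mu_{\bm B}(w)=\nu(w)\qquad\text{for }1\le|w|\le L.
\]
All their members have the same trace $t$ and have dimension at most $t$, where
\[
t\le1224\,k^2M/b+12\,bk^LL^6 .
\]
\end{lem}

Together the two lemmas show that a difference which is small in operator norm can always be hidden, however large it is in trace norm.

\begin{theorem}\label{thm:blind}
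There is $c_{k,\eps}\in(0,1/2)$ with the following property. If $\br,\bs\in\cS$ satisfy
\[
\|\br-\bs\|\le\frac{c_{k,\eps}}{\sqrt n\log^2n},
\]
then there are $\tilde{\br},\tilde{\bs}\in\cS$ with $\|\tilde{\br}-\br\|_1\le\eps$, $\|\tilde{\bs}-\bs\|_1\le\eps$ and $\TD_n(\tilde{\br},\tilde{\bs})\le1/100$. One may take $c_{k,\eps}=(\eps/2k)^{Ck/\eps^2}$ in general, and $c_{1,\eps}=c\eps^3$.
\end{theorem}

Conversely, everything above the scale $n^{-1/2}$ can be learned up to a common unitary, with no restriction on rank or dimension.

\begin{theorem}\label{thm:learn}
Let $j\ge1$ be an integer and let $n\ge C_0k^5j^2\eps^{-8}$. There is a measurement with finitely many outcomes $\hat{\br}\in\cS$ such that, for every $\br\in\cS$, we have $\dist_j(\hat{\br},\br)\le\eps$ with probability at least $0.99$.
\end{theorem}

Given such an outcome, define the estimator
\begin{equation}\label{eq:est}
\hat\Phi=\frac12\Big(\sup_{\mathcal B}\Phi+\inf_{\mathcal B}\Phi\Big),\qquad
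\mathcal B=\Big\{\bs\in\cS:\max_r\|\sigma_r-\hat\rho_r\|_{(j)}\le\eps/4\Big\}.
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
Let $C_{k,\eps}=Ck^{5/2}\eps^{-4}$. For every $d$ and every bounded invariant $\Phi$,
\begin{equation}\label{eq:main}
\frac12\,\omega_\infty\Big(\frac{c_{k,\eps}}{\sqrt n\log^2n}\Big)-\omega_1(\eps)\ \le\ R_n(\Phi)\ \le\ \frac12\,\omega_\infty\Big(\frac{C_{k,\eps}}{\sqrt n}\Big)+\omega_1(\eps).
\end{equation}
The upper bound is attained by a measurement that does not depend on $\Phi$.
\end{theorem}

To express this in terms of copies, define the copy complexity and the \emph{effective dimension} of $\Phi$ at accuracy $u$ by
\[
n_\Phi(u)=\min\{n\ge2:R_n(\Phi)\le u\},\qquad d_\Phi(u)=\inf\{t\ge1:\omega_\infty(1/t)\le2u\}.
\]

\begin{cor}\label{cor:copies}
If $\Phi$ is continuous and invariant and $\omega_1(\eps)\le\eta<u$, then, with implied constants depending only on $k$ and $\eps$,
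\[
\frac{d_\Phi(u+\eta)^2}{\log^4(e\,d_\Phi(u+\eta))}\ \lesssim\ n_\Phi(u)\ \lesssim\ d_\Phi(u-\eta)^2 .
\]
\end{cor}

\begin{rem}
The exponential dependence of $c_{k,\eps}$ on $\eps$ for $k\ge2$ arises only when the large and small eigenvalues are separated in Lemma~\ref{lem:cut}. For tuples that are already separated, in particular for tuples with no large eigenvalues, Lemma~\ref{lem:block} gives polynomial dependence on both $k$ and $\eps$. We do not know whether this holds in general. We make no claim about the cost of computing \eqref{eq:est}.
\end{rem}

\subsection{Sharpness of the two scales}

The factor $\log^2n$ in \eqref{eq:main} cannot be replaced by $o(\log^2n)$. Take $k=1$, $d$ even and $\Phi(\rho)=\|\rho-I/d\|_1$. Then $\omega_1(\eps)\le\eps$, and comparing $I/d$ with a maximally mixed state of rank $d/2$ gives $\omega_\infty(1/d)\ge1$. By \cite{BST}, the spectrum can be learned to any constant accuracy in total variation from $O(d^2/\log^4d)$ copies. Hence $R_n(\Phi)\le1/10$ for some $n$ with $\sqrt n\log^2n=O(d)$.

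At the other end, two states can be as hard as tomography, with no logarithmic saving.

\begin{theorem}\label{thm:equiv}
Let $k=2$. There is $c_1>0$ such that, for all large $d$, some $\br,\bs\in\cS$ satisfy
\[
\min_U\|\br-U\bs U^*\|_1\ge c_1\qquad\text{and}\qquad\TD_n(\br,\bs)\le1/100\quad\text{for }n\le c_1d^2.
\]
Consequently, deciding whether an unknown pair is unitarily equivalent to a given pair, or is $c_1$-far from every such pair, takes $\Theta(d^2)$ copies in the worst case.
\end{theorem}

If $\Phi$ is the distance to the orbit of this $\br$, then $\omega_1(\eps)\le\eps$ and $\omega_\infty(\tau)\le d\tau$, while $R_n(\Phi)\ge c_1/2$ for $n\le c_1d^2$. So for $\eps<c_1/2$ the scale $C_{2,\eps}/\sqrt n$ in \eqref{eq:main} cannot be replaced by $o(1/\sqrt n)$.

\subsection{Specialization to one state}

For $k=1$, an invariant function is a symmetric function of the spectrum. Let $R^{\rm cl}_s(\Phi)$ be the minimax error for estimating the same function of a distribution on $[d]$ from $s$ independent samples. This is the problem faced by an observer who knows the eigenbasis.

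\begin{cor}\label{cor:classical}
If $k=1$ and $s\ge C\eps^{-4}\sqrt n\log^2n$, then $R^{\rm cl}_s(\Phi)\le R_n(\Phi)+2\omega_1(\eps)$.
\end{cor}

Thus every classical lower bound of $s$ samples yields a quantum lower bound of order $\eps^8s^2/\log^4s$ copies, at an accuracy smaller by $2\omega_1(\eps)$. Since the dependence on $\eps$ is polynomial, only polylogarithmic factors are lost for functions such as the entropy, whose modulus $\omega_1$ grows logarithmically with $d$.

\section{Examples}\label{sec:ex}

\begin{example}[Flat tuples]\label{ex:flat}
Call $\br$ \emph{flat} if $\|\br\|\le K/d$, where $K$ is a constant. Any two flat tuples are within $K/d$ in operator norm. By Corollary~\ref{cor:copies}, every invariant function that is continuous uniformly in $d$, and that varies by a fixed amount over flat tuples, needs $\Omega(d^2/\log^4d)$ copies. This holds for every fixed accuracy better than that of the best constant estimator on flat tuples.
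\end{example}

\begin{example}[Distance from commutativity]
Let $\Phi(\rho_1,\rho_2)$ be the trace-norm distance to the set of commuting pairs. This function has no classical counterpart. Let $d$ be even, let $X,Z$ be anticommuting Hermitian unitaries, and put $\br=((I+X)/d,(I+Z)/d)$. Suppose that a commuting pair is within $u$ of $\br$. In its eigenbasis, the off-diagonal parts of $X/d$ and $Z/d$ have trace norm at most $2u$. Pairing them with $X$ and $Z$ gives
\[
2-\frac1d\sum_i(X_{ii}^2+Z_{ii}^2)\le4u.
\]
Anticommutation implies $X_{ii}^2+Z_{ii}^2\le1$, so $\Phi(\br)\ge1/4$. Since $\Phi(I/d,I/d)=0$, Example~\ref{ex:flat} shows that estimating $\Phi$ to within $1/10$ needs $\Omega(d^2/\log^4d)$ copies.
\end{example}

\begin{example}[Ky Fan distances]
For $\Phi(\rho_1,\rho_2)=\|\rho_1-\rho_2\|_{(j)}$ we have $\omega_\infty(\tau)\le2j\tau$. If $d\ge2j$, then equal and orthogonal maximally mixed states of rank $j$ show that $\omega_\infty(1/j)\ge1$. At any fixed accuracy below $1/2$, the copy complexity is therefore between order $j^2/\log^4(ej)$ and order $j^2$, whatever the dimension and the ranks.
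\end{example}

\begin{example}[Approximately low rank]
Suppose that $\|\br-\br'\|_1\le\eta$ for some tuple $\br'$ of states of rank at most $j$. Replace the outcome of Theorem~\ref{thm:learn} by a $\dist_j$-nearest tuple $\hat{\br}'$ of such states. Then $\dist_j(\hat{\br}',\br')\le2(\eps+\eta)$. The differences have rank at most $2j$, so
\[
\min_U\|\hat{\br}'-U\br U^*\|_1\le4\eps+5\eta.
\]
The number of copies is $O(j^2)$ for fixed $k$ and $\eps$. This answers the robustness question of \cite{LT} at constant accuracy.
\end{example}

\section{Background}\label{sec:back}

\subsection{The symmetric group}

For $S\subset[N]$, let $\cA_S\subset\cA_{[N]}$ be the complex group algebra of the permutations of $S$, with $\pi^*=\pi^{-1}$. A permutation acts on a tensor product by moving factor $i$ to position $\pi(i)$. Let $\varphi(y)$ be the coefficient of the identity in $y$. Then $\varphi$ is a faithful tracial state. Elements of $\cA_S$ and $\cA_{S^c}$ commute, and $\varphi$ factorizes on their products.

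The simple summands of $\cA_S$ are indexed by Young diagrams with $|S|$ boxes. Let $\Pi_S^h$ be the central projection onto the diagrams with at most $h$ rows. For a positive integer $m$, put
\[
\Omega_S=\sum_\pi m^{\#\pi-|S|}\,\pi\in\cA_S,
\]
where $\#\pi$ is the number of cycles of $\pi$ on $S$. The content of a box is its column index minus its row index. We fix
\[
h_0=\lceil6\sqrt{kn}\rceil,\qquad\text{so that}\qquad k4^{-h_0}\le4^{-6}.
\]

\begin{lem}\label{lem:sym}
\begin{enumerate}
\item[(a)] Every $0\le F\le I$ that commutes with all $U^{\otimes N}$ is the image of some $y\in\cA_{[N]}$ with $0\le y\le1$.
\item[(b)] If $S'\subset S$, then $\Pi^h_S\le\Pi^h_{S'}$.
\item[(c)] The element $\Omega_S$ is central and positive, and $\varphi(\Omega_S)=1$. On a given diagram it acts as the product of $1+\mathrm{content}/m$ over the boxes.
\item[(d)] Let $t\in S$, $S'=S\setminus\{t\}$ and $J=\sum_{i\in S'}(t\,i)$. Then $J$ commutes with $\cA_{S'}$, $\Omega_S=(1+J/m)\Omega_{S'}$, and $J\Pi^h_{S'}\ge-h\Pi^h_{S'}$.
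\item[(e)] For every state $\rho$ and $|S|\le n$, we have $\Tr(\rho^{\otimes S}\Pi_S^{h_0})\ge1-4^{-h_0}$. For every $\br\in\cS$, we have $\Tr(\br^{\otimes n}\Pi_{[N]}^{kh_0})\ge1-4^{-6}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Schur--Weyl duality and (b) is the branching rule. Parts (c) and (d) follow from the identity of Jucys \cite{Juc} and the fact that $J$ acts by the content of the added box \cite{OV}.

For (e), the diagram measured on $\rho^{\otimes S}$ is distributed as the RSK shape of an i.i.d.\ word; see \cite{OW15}. It has more than $h_0$ rows only if the word has a strictly decreasing subsequence of length $h_0+1$. The probability of this is at most
\[
\binom n{h_0+1}\frac1{(h_0+1)!}\le\Big(\frac{e^2n}{(h_0+1)^2}\Big)^{h_0+1}\le4^{-h_0}.
\]
By the Littlewood--Richardson rule, $k$ diagrams with at most $h_0$ rows each combine only into diagrams with at most $kh_0$ rows. A union bound gives the last claim.
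\end{proof}

\subsection{Moment sequences}

Label $i\in[N]$ by the letter $x_i\in[k]$ for which the $i$th factor of $\br^{\otimes n}$ is $\rho_{x_i}$.

\begin{definition}
For a moment sequence $\mu$, define $\psi^\mu_S\in\cA_S$ by
\[
\psi_S^\mu=\sum_\pi\Big(\prod_{\text{cycles }(i_1\cdots i_\ell)\text{ of }\pi}\mu(x_{i_1}\cdots x_{i_\ell})\Big)\pi,
\]
where $\pi$ runs over the permutations of $S$ and $\psi^\mu_\emptyset=1$. We abbreviate $\psi_S^{\mu_{\bm A}}$ to $\psi_S^{\bm A}$.
\end{definition}

For example, $\mu(w)=m^{1-|w|}$ gives $\psi^\mu_S=\Omega_S$. Expanding a trace along cycles gives
\begin{equation}\label{eq:density}
\Tr\Big(y\bigotimes_{i\in S}A_{x_i}\Big)=\varphi(y\,\psi_S^{\bm A}),\qquad y\in\cA_S.
\end{equation}
In particular, $\psi_S^{\bm A}\ge0$ when $\bm A$ is positive. Assigning each cycle to one of two summands gives
\begin{equation}\label{eq:add}
\psi_{[N]}^{\mu+\mu'}=\sum_{S\subset[N]}\psi^{\mu}_{S^c}\,\psi^{\mu'}_S .
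\end{equation}
This identity holds whether or not $\mu$ and $\mu'$ are the moments of actual matrices.

\subsection{Two channels and Gaussian matrices}

\begin{lem}[{\cite{YSM,LT} and \cite[Lemma 2.11]{TWZ}}]\label{lem:channels}
Let $D\le d$.
\begin{enumerate}
\item[(a)] There is a channel that maps $V^{\otimes N}XV^{*\otimes N}$ to $\int U^{\otimes N}XU^{*\otimes N}dU$, for every isometry $V:\C^D\to\C^d$ and every operator $X$ on $(\C^D)^{\otimes N}$. The integral is over the unitary group of $\C^D$.
\item[(b)] There is a channel that maps $\sigma^{\otimes n}$, for every state $\sigma$ on $\C^D$, to a mixture of pure states $|M\rangle\langle M|^{\otimes n}$ with $M\in\C^{D\times D}$ and $MM^*=\sigma$.
\end{enumerate}
\end{lem}

Let $|X|_j$ be the Euclidean norm of the $j$ largest singular values of $X$. This is a norm, and by \cite[Chapter IV]{Bha},
\begin{equation}\label{eq:kyfan}
|X|_j\le\min(\|X\|_2,\sqrt j\,\|X\|),\qquad\|XY^*\|_{(j)}\le|X|_j|Y|_j.
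\end{equation}
Let $G$ have $m$ columns and independent standard complex Gaussian entries. Chevet's inequality and Gaussian concentration \cite{Ver} give, for any fixed matrix $B$ and any $u>0$,
\begin{equation}\label{eq:gauss}
\Pr\Big(|BG|_j>C\sqrt j\,(\|B\|_2+\sqrt m\,\|B\|)+u\Big)\le e^{-cu^2/\|B\|^2}.
\end{equation}

\section{Proof of main results}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:compare}}

We charge the whole difference between the two tuples to the maximally mixed block. The resulting moment sequence need not come from any matrices, so the argument takes place in the group algebra.

Set $h=kh_0$ and write $\Pi_S=\Pi_S^h$. The hypothesis on $m$ gives $m\ge2h$ and $m^2\ge2N$. Define
\[
a(w)=\gamma^{-|w|}\big(\mu_{\bs}(w)-\mu_{\br}(w)\big),\qquad\mu(w)=m^{1-|w|}+a(w),
\]
and for the empty word put $a(\emptyset)=0$ and $\mu(\emptyset)=m$. Let $a_\ell=\max_{|w|=\ell}|a(w)|$. Then $a_0=a_1=0$ and $\Delta=\sum_\ell(2N)^\ell a_\ell^2$. Write $\psi_S=\psi_S^\mu$ and $\eta_S=\psi_S-\Omega_S$.

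By Lemma~\ref{lem:sym}(c), $\Omega_S$ is invertible on the range of $\Pi_S$. Let $W_S=\Omega_S^{-1}\Pi_S$, and define a seminorm on $\cA_S$ by
\[
\|y\|_S^2=\varphi(yW_Sy^*).
\]
Note that $\|\Omega_S\|_S^2=\varphi(\Omega_S\Pi_S)\le1$. By Cauchy--Schwarz, it follows that $\varphi(|y\Pi_S|)\le\|y\|_S$.

\paragraph{Reduction to the block.}
We have $\mu_{\br}(w)=\mu_{\bm X}(w)+\gamma^{|w|}m^{1-|w|}$ and $\mu_{\bs}(w)=\mu_{\bm X}(w)+\gamma^{|w|}\mu(w)$. Hence \eqref{eq:add} gives
\[
\psi^{\bs}_{[N]}-\psi^{\br}_{[N]}=\sum_S\gamma^{|S|}\psi^{\bm X}_{S^c}\,\eta_S .
\]
An optimal test between the two Haar averages commutes with all $U^{\otimes N}$. By Lemma~\ref{lem:sym}(a) and \eqref{eq:density}, we therefore have $\TD_n(\br,\bs)=\varphi(y(\psi^{\bs}_{[N]}-\psi^{\br}_{[N]}))$ for some $0\le y\le1$.

The part $y(1-\Pi_{[N]})$ contributes at most $4^{-6}$, by Lemma~\ref{lem:sym}(e). For the remaining part, recall that $\Pi_{[N]}$ is central and equals $\Pi_{[N]}\Pi_S$, and that $\psi^{\bm X}_{S^c}$ is positive with $\varphi(\psi^{\bm X}_{S^c})=(1-\gamma)^{N-|S|}$. We obtain
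\begin{equation}\label{eq:reduce}
\TD_n(\br,\bs)\le4^{-6}+\sum_S\gamma^{|S|}(1-\gamma)^{N-|S|}\varphi(|\eta_S\Pi_S|)\le4^{-6}+\max_S\|\eta_S\|_S .
\end{equation}

\paragraph{Removing one copy.}
Fix $t\in S$, and let $S'$ and $J$ be as in Lemma~\ref{lem:sym}(d). On the range of $\Pi_{S'}$ we have $1+J/m\ge1/2$, so $\widetilde W=(1+J/m)^{-1}W_{S'}$ is well defined. Since $W_S=\widetilde W\Pi_S$ and all these factors commute,
\begin{equation}\label{eq:weights}
W_S\le\widetilde W\le2W_{S'}.
\end{equation}
The identity and the transpositions $(t\,i)$ represent distinct cosets of the permutations of $S'$. Therefore, for $y_0,y_i\in\cA_{S'}$,
\begin{equation}\label{eq:orth}
y=y_0+\sum_{i\in S'}(t\,i)y_i\quad\Longrightarrow\quad\varphi(yW_{S'}y^*)=\|y_0\|_{S'}^2+\sum_{i\in S'}\|y_i\|_{S'}^2 .
\end{equation}

For a possibly empty word $w$, let $\psi_S[t,w]$ be defined like $\psi_S$, with the letter $x_t$ replaced by $w$. A permutation of $S$ either fixes $t$ or is uniquely of the form $(t\,i)\pi'$ with $\pi'$ a permutation of $S'$. In the second case, $t$ is inserted just before $i$ in a cycle of $\pi'$. Thus
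\begin{equation}\label{eq:rec}
\psi_S[t,w]=\mu(w)\psi_{S'}+\sum_{i\in S'}(t\,i)\,\psi_{S'}[i,wx_i].
\end{equation}
For a letter $r$, put $\xi^r_S[t,w]=\psi_S[t,rw]-m^{-1}\psi_S[t,w]$. The maximally mixed moments cancel in this difference, so that
\begin{equation}\label{eq:recxi}
\xi^r_S[t,w]=\big(a(rw)-a(w)/m\big)\psi_{S'}+\sum_{i\in S'}(t\,i)\,\xi^r_{S'}[i,wx_i].
\end{equation}
Let $\Lambda=\max_S\|\psi_S\|_S<\infty$ and $b_\ell=a_{\ell+1}+a_\ell/m$. We claim that $\xi=\xi_S^r[t,w]$ always satisfies
\begin{equation}\label{eq:xibound}
\varphi(\xi W_{S'}\xi^*)\le\Lambda^2\sum_{\ell\ge0}(2N)^\ell b_{|w|+\ell}^2 .
\end{equation}
Indeed, by \eqref{eq:orth} and \eqref{eq:recxi}, the left side is at most
\[
\Lambda^2b_{|w|}^2+\sum_{i\in S'}\|\xi^r_{S'}[i,wx_i]\|_{S'}^2.
\]
There are at most $N$ terms in the sum. By \eqref{eq:weights}, each is at most twice the left side of \eqref{eq:xibound} for the triple $(S',i,wx_i)$. The claim follows by induction on $|S|$.

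\paragraph{Summing the increments.}
Taking $w=\emptyset$ in \eqref{eq:rec} gives $\psi_S[t,\emptyset]=(m+J)\psi_{S'}$. With $\xi=\xi^{x_t}_S[t,\emptyset]$, Lemma~\ref{lem:sym}(d) then yields
\[
\eta_S=\eta_{S'}(1+J/m)+\xi .
\]
By \eqref{eq:weights},
\[
\|\eta_S\|_S^2\le\varphi\big(\eta_{S'}(1+J/m)W_{S'}\eta_{S'}^*\big)+2\operatorname{Re}\varphi(\xi W_{S'}\eta_{S'}^*)+\varphi(\xi\widetilde W\xi^*).
\]
Since $\varphi$ vanishes on $(t\,i)\cA_{S'}$, the first term equals $\|\eta_{S'}\|^2_{S'}$. The second term is zero for the same reason, because the coefficient of $\psi_{S'}$ in \eqref{eq:recxi} vanishes when $w=\emptyset$. The third term is at most $2\Lambda^2\sum_\ell(2N)^\ell b_\ell^2$, by \eqref{eq:weights} and \eqref{eq:xibound}. Starting from $\eta_\emptyset=0$ and adding at most $N$ elements, we find
\[
\max_S\|\eta_S\|_S^2\le\Lambda^2\sum_{\ell\ge0}(2N)^{\ell+1}b_\ell^2\le\Lambda^2\Big(2\Delta+\frac{4N}{m^2}\Delta\Big)\le4\Delta\Lambda^2 .
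\]
Finally, $\Lambda\le1+\max_S\|\eta_S\|_S$ and $\Delta\le10^{-6}$, so $\max_S\|\eta_S\|_S\le0.003$. Together with \eqref{eq:reduce}, this proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:match}}

We use one family of small matrices for each word. A mixture over scales selects the length of the word, and a mixture over phases selects the word itself. The next lemma supplies the two mixtures. Its proof uses classical facts about polynomials.

\begin{lem}\label{lem:mix}
Let $L\ge2$ and $b\ge1$.
\begin{enumerate}
\item[(a)] For each $2\le\ell\le L$ there are at most $L+1$ points $s_i\in[1,2bL^2]$ and real weights $\lambda_i$ such that
\[
\sum_i\lambda_is_i^p=\delta_{p\ell}\quad(1\le p\le L),\qquad\sum_i|\lambda_i|s_i\le17b^{1-\ell}.
\]
\item[(b)] For each $z\in\C$ there are multisets $\Theta,\Theta'$ on the unit circle, of equal size at most $18|z|+3L$, such that
\[
\sum_{\zeta\in\Theta'}\zeta^p-\sum_{\zeta\in\Theta}\zeta^p=z\,\delta_{p1}\quad(1\le p\le L).
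\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $f$ be a real polynomial of degree less than $L$ with $|f|\le1$ on $[1,1+bL^2]$. The increasing affine map of this interval onto $[-1,1]$ sends each complex $s$ with $|s|\le b$ to a point $v$ with $|v+1|\le\delta:=4/L^2$. Bernstein's growth inequality gives
\[
|f(s)|\le\max_\pm\big|v\pm\sqrt{v^2-1}\big|^L\le\big(1+\delta+\sqrt{\delta(2+\delta)}\big)^L\le e^{L\sqrt{2\delta}}<17.
\]
By Cauchy's estimate, the functional that extracts the coefficient of $s^{\ell-1}$ has norm at most $17b^{1-\ell}$. By the Hahn--Banach and Carath\'eodory theorems, it can be written as $f\mapsto\sum_i\lambda_i'f(s_i)$, with at most $L+1$ points of the interval and $\sum_i|\lambda_i'|\le17b^{1-\ell}$. Take $\lambda_i=\lambda_i'/s_i$.

(b) First let $|z|\le L/6$, and put $Q(v)=\sum_{p\le L}(-zv)^p/p!$. For $|v|\le1$,
\[
|Q(v)-e^{-zv}|\le\sum_{p>L}(e/6)^p<(e/6)^L<e^{-L/6}\le|e^{-zv}|,
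\]
so $Q$ has no zeros in the closed unit disc. Let $Q^\sharp(v)=v^{2L+1}\overline{Q(1/\bar v)}$. The function $Q^\sharp/Q$ has modulus one on the circle and vanishes at $0$, so its modulus is less than one inside. Hence $P=Q+Q^\sharp$ has no zeros inside the circle. Its zeros are symmetric under $v\mapsto1/\bar v$, so it has none outside either. Thus $P(v)=\prod_{i=1}^{2L+1}(1-\zeta_iv)$ with $|\zeta_i|=1$. Since $P(v)=e^{-zv}+O(v^{L+1})$, taking logarithms gives $\sum_i\zeta_i^p=z\delta_{p1}$ for $1\le p\le L$. Let $\Theta'=\{\zeta_i\}$, and let $\Theta$ consist of the roots of unity of order dividing $2L+1$.

For general $z$, split it into $\lceil6|z|/L\rceil$ equal parts and take unions. The size is at most $3L(6|z|/L+1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:match}]
Fix a word $w$ of length $\ell\in[2,L]$ and a number $\zeta=\alpha^\ell$ with $|\alpha|=1$. Writing $E_{i,i'}$ for matrix units with indices modulo $\ell$, define $\ell\times\ell$ matrices
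\[
V_r=\alpha\sum_{i:\,w_i=r}E_{i,i+1},\qquad G_r=I+\tfrac12(V_r+V_r^*).
\]
Then $0\le G_r\le2I$ and $\Tr G_r=\ell$. Call this tuple $\bm G(w,\zeta)$.

In the expansion of a mixed moment of $\bm G(w,\zeta)$, a term has nonzero trace only if the number of factors $V$ minus the number of factors $V^*$ is a multiple of $\ell$. Hence, for every word $v$,
\[
\mu_{\bm G(w,\zeta)}(v)=\sum_{|p|\le|v|/\ell}g_p(w,v)\zeta^p,
\]
with coefficients that do not depend on $\zeta$. If $|v|=\ell$, then $p=1$ forces all factors to be of type $V$, and $p=-1$ forces all of them to be of type $V^*$. In that case
\[
g_1(w,v)=2^{-\ell}\kappa(w,v),\qquad g_{-1}(w,v)=2^{-\ell}\kappa(w,v^*),
\]
where $\kappa(w,v)$ counts how many of the $\ell$ cyclic shifts of $w$ equal $v$.

For each $w$, take the points and weights of Lemma~\ref{lem:mix}(a) for $\ell=|w|$. For each $i$, apply Lemma~\ref{lem:mix}(b) with
\[
z=2^{\ell-1}\ell^{-1}\lambda_i\,\nu(w).
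\]
Include a direct summand $s_i\bm G(w,\zeta)$ in $\bm B$ for each $\zeta\in\Theta$, and in $\bm B'$ for each $\zeta\in\Theta'$. For $1\le|v|\le L$, the summands attached to $w$ contribute
\[
\frac{2^{\ell-1}}{\ell}\Big(\sum_i\lambda_is_i^{|v|}\Big)\Big(\nu(w)g_1(w,v)+\overline{\nu(w)}g_{-1}(w,v)\Big)
\]
to $\mu_{\bm B'}(v)-\mu_{\bm B}(v)$. This vanishes unless $\ell=|v|$. The total is therefore $0=\nu(v)$ when $|v|=1$, and for $|v|=\ell\ge2$ it is
\[
\frac1{2\ell}\sum_{|w|=\ell}\Big(\nu(w)\kappa(w,v)+\overline{\nu(w)}\kappa(w,v^*)\Big)=\frac12\big(\nu(v)+\overline{\nu(v^*)}\big)=\nu(v).
\]

Each summand has norm at most $4bL^2$. Its members all have trace $s_i\ell$, which is at least their dimension. Summing over summands gives
\[
t\le\sum_{\ell=2}^Lk^\ell\Big(9\cdot2^\ell M\cdot17b^{1-\ell}+2L\cdot3L\cdot2bL^3\Big)\le\frac{1224\,k^2M}b+12\,bk^LL^6,
\]
where we used $2k/b\le1/2$.
\end{proof}

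\subsection{Proof of Theorem \ref{thm:blind}}

\subsubsection{Tuples with a common block}

\begin{lem}\label{lem:block}
Let $\tau=c_0\eps^2k^{-5}n^{-1/2}(\log n)^{-2}$, with $c_0$ small enough. Suppose that $\br=\bm H\oplus\bm T$ and $\bs=\bm H\oplus\bm T'$ belong to $\cS$, and that $\|\bm T\|,\|\bm T'\|\le\tau$. Then there are $\tilde{\br},\tilde{\bs}\in\cS$, within $17\eps$ of $\br$ and $\bs$ respectively in trace norm, with $\TD_n(\tilde{\br},\tilde{\bs})\le1/100$.
\end{lem}

\begin{proof}
Set
\[
m=\lfloor\eps/\tau\rfloor,\qquad b=5000k^2/\eps,\qquad L=1+\Big\lceil\frac{\log n}{4\log(2k)}\Big\rceil .
\]
Then $2\le L\le4\log n$, $k^L\le k^2n^{1/4}$ and $(2k)^{4L}\ge N$. For small $c_0$ we also have $m\ge14k^{3/2}\sqrt n$.

Let $q$ be the dimension of $\bm T$. If $q\le3m$, then $\|\br-\bs\|_1\le q\tau\le3\eps$, and we take $\tilde{\br}=\tilde{\bs}=\br$. Otherwise we first free $2m$ dimensions. Choose a projection $P$ of rank $3m$ in the second block and put
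\[
\hat T_r=(I-P)T_r(I-P)\big|_{\ker P}\oplus\frac{\Tr(PT_r)}mI_m .
\]
This matrix has dimension $q-2m$, the same trace as $T_r$, and norm at most $3\tau$. Moreover $\|\hat T_r\oplus0-T_r\|_1\le9m\tau\le9\eps$. Define $\hat T'_r$ in the same way.

For any tuple, $|\mu_{\bm A}(w)|\le\|\bm A\|_1\|\bm A\|^{|w|-1}$. Hence
\[
\nu(w)=(3\tau)^{-|w|}\big(\mu_{\hat{\bm T}}(w)-\mu_{\hat{\bm T}'}(w)\big)
\]
satisfies the hypotheses of Lemma~\ref{lem:match} with $M=1/\tau$. For small $c_0$, the resulting tuples $\bm B,\bm B'$ have
\[
t\le\frac\eps{4\tau}+Ck^4\eps^{-1}n^{1/4}\log^6n\le\frac\eps{2\tau}\le m.
\]
Pad them with zeros to dimension $m$. With $Z=1+3\tau t+\eps\le1+4\eps$, define
\[
\tilde{\br}=\frac1Z\Big(\bm H\oplus\hat{\bm T}\oplus3\tau\bm B\oplus\frac\eps mI_m\Big),\qquad
\tilde{\bs}=\frac1Z\Big(\bm H\oplus\hat{\bm T}'\oplus3\tau\bm B'\oplus\frac\eps mI_m\Big).
\]
These tuples lie in $\cS$, and they are within $9\eps+4\eps+4\eps$ of $\br$ and $\bs$. Their moments agree on all words of length at most $L$.

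We apply Lemma~\ref{lem:compare} with $\gamma=\eps/Z$. For $|w|=\ell>L$, the contributions of $\bm H$ cancel, and
\[
\gamma^{-\ell}|\mu_{\tilde{\br}}(w)-\mu_{\tilde{\bs}}(w)|\le\eps^{-\ell}\big(2(3\tau)^{\ell-1}+6\eps(12bL^2\tau)^{\ell-1}\big)\le\beta^{\ell-1},\qquad\beta:=\frac{96bL^2\tau}\eps .
\]
For small $c_0$ we have $2N\beta^2\le Cc_0^2k^{-5}\le10^{-4}(2k)^{-4}$. Consequently
\[
\Delta\le2N\sum_{\ell\ge L}(2N\beta^2)^\ell\le4N\cdot10^{-8}(2k)^{-4L}\le10^{-6}.\qedhere
\]
\end{proof}

\subsubsection{The general case}

It remains to produce the common block. The large and small eigenspaces of $\sum_r\rho_r$ need not be invariant under the individual states, so we cut at a scale that carries little mass.

\begin{lem}\label{lem:cut}
Let $\br,\bs\in\cS$ satisfy $\|\br-\bs\|\le\delta$, where $\delta>0$, and let $K=\lceil k/\eps^2\rceil$. In a suitable basis there are $\bm H\oplus\bm T$ and $\bm H\oplus\bm T'$ in $\cS$, within $8\eps$ of $\br$ and $\bs$ respectively in trace norm, with
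\[
\|\bm T\|,\|\bm T'\|\le3K^Kk\delta/\eps.
\]
If $k=1$, the factor $K^K$ may be omitted.
\end{lem}

\begin{proof}
Let $\bar\rho=\sum_r\rho_r$ and $s_0=k\delta/\eps$. Among the $K$ intervals $(s_0K^i,s_0K^{i+1}]$ with $0\le i<K$, there is one, say $(s,Ks]$, in which the eigenvalues of $\bar\rho$ sum to at most $\eps^2$. Let $Q,P_1,P_2$ be the spectral projections of $\bar\rho$ for $[0,s]$, $(s,Ks]$ and $(Ks,\infty)$, and let $P=P_1+P_2$. Since $\rho_r\le\bar\rho$ and $\rank P_2\le k/(Ks)$,
\[
\|P_1\rho_rQ\|_1\le\|P_1\rho_r^{1/2}\|_2\le\eps,\qquad
\|P_2\rho_rQ\|_1\le\|P_2\rho_r^{1/2}\|_1\|\rho_r^{1/2}Q\|\le\sqrt{s\rank P_2}\le\eps .
\]
Thus $\|P\rho_rQ\|_1\le2\eps$. If $k=1$ we simply take $s=s_0$, since then $P\rho_1Q=0$.

Let $H_r=P\rho_rP$ and $T_r=Q\rho_rQ$. Then $\|T_r\|\le s$ and $\|H_r+T_r-\rho_r\|_1\le4\eps$. Because $\rank P\le k/s\le\eps/\delta$, we also have $\|P(\rho_r-\sigma_r)\|_1\le\eps$. It follows that $\|P\sigma_rQ\|_1\le3\eps$ and
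\[
\|H_r+Q\sigma_rQ-\sigma_r\|_1\le7\eps.
\]
Finally we correct the trace. The number $g=\Tr Q(\sigma_r-\rho_r)$ satisfies $|g|\le\min(\eps,\delta\rank Q)$. If $g\ge0$, let $T'_r$ be $Q\sigma_rQ$ scaled down to have the trace of $T_r$. If $g<0$, let $T_r'=Q\sigma_rQ+|g|Q/\rank Q$. Either change costs at most $\eps$, and $\|T_r'\|\le s+2\delta\le3s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blind}]
Take $\delta=\eps\tau/(3kK^K)$, omitting $K^K$ if $k=1$. Lemmas~\ref{lem:cut} and~\ref{lem:block} give the conclusion with $25\eps$ in place of $\eps$. Replacing $\eps$ by $\eps/25$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:learn}}

\subsubsection{States with a small common support}

\begin{lem}\label{lem:lowrank}
Let $D\le d$ and $jD\le c\eps^2n$. There is a measurement, whose outcome is a positive tuple $\hat{\bm A}$ on $\C^d$, with the following property. If the members of $\bs\in\cS$ are supported on a common subspace of dimension $D$, then on input $\bs^{\otimes n}$,
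\[
\Pr\big(\dist_j(\hat{\bm A},\bs)>15\eps\big)\le Cke^{-c\eps^2n}.
\]
\end{lem}

\begin{proof}
Apply the channel of Lemma~\ref{lem:channels}(a), and then that of Lemma~\ref{lem:channels}(b) to each group of $n$ copies. The result is a mixture of states $\bigotimes_r|M_r\rangle\langle M_r|^{\otimes n}$ for which $(M_rM_r^*\oplus0)_r$ is unitarily equivalent to $\bs$. Condition on the $M_r$.

On each group, perform Hayashi's covariant measurement \cite{Hay} in Gaussian form. Its outcome is a matrix $Y\in\C^{D\times D}$, and its operator density is $|Y\rangle\langle Y|^{\otimes n}/n!$ with respect to the standard complex Gaussian law. By Wick's formula, this density integrates to the projection onto the symmetric subspace. Complete the measurement arbitrarily on the orthogonal complement.

The outcome $Y_r$ has density $|\langle M_r,Y\rangle|^{2n}/n!$, so only its component along $M_r$ is not Gaussian. We may therefore write
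\[
Y_r=G+\big(\sqrt\Gamma e^{i\theta}-\langle M_r,G\rangle\big)M_r,
\]
where $G$ is a standard Gaussian matrix, $\Gamma$ has the Gamma distribution with shape $n+1$, and $\theta$ is real. By \eqref{eq:gauss} and scalar tail bounds, outside an event of probability $Ce^{-c\eps^2n}$,
\[
\Big|\frac{Y_r}{\sqrt n}-e^{i\theta}M_r\Big|_j\le\frac{|G|_j}{\sqrt n}+\frac{|\langle M_r,G\rangle|}{\sqrt n}+\Big|\sqrt{\Gamma/n}-1\Big|\le3\eps .
\]
Then \eqref{eq:kyfan} gives $\|Y_rY_r^*/n-M_rM_r^*\|_{(j)}\le6\eps+9\eps^2\le15\eps$. Output $\hat A_r=Y_rY_r^*/n\oplus0$.
\end{proof}

\subsubsection{States of arbitrary rank}

We show that, apart from a piece of small trace, $\br^{\otimes n}$ is dominated by a multiple of a mixture of low-rank inputs. The multiple is exponentially large, but its exponent is smaller than the one in Lemma~\ref{lem:lowrank}.

\begin{proof}[Proof of Theorem \ref{thm:learn}]
Let $m=\lceil C_2kh_0/\eps^2\rceil$ and $D=\min(d,2km)$. We choose $C_2$ large first, and then $C_0$. This ensures $m\ge2h_0$, $jD\le c\eps^2n$ and $j/m\le c\eps^2$. Use the measurement of Lemma~\ref{lem:lowrank}. Fix $\br$, and let $F$ be the measurement operator of the event $\dist_j(\hat{\bm A},\br)>18\eps$.

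Split $\rho_r=H_r+T_r$ spectrally, with $H_r$ carrying the eigenvalues above $1/m$. Let $G_1,\ldots,G_k$ be independent $d\times m$ standard complex Gaussian matrices, and put
\[
K_r=\frac1mT_r^{1/2}G_rG_r^*T_r^{1/2},\qquad A_r=H_r+K_r,\qquad\sigma_r=\frac{A_r}{\Tr A_r}.
\]
Each $\sigma_r$ has rank at most $2m$, so Lemma~\ref{lem:lowrank} applies to $\bs$.

\emph{Domination.} Wick's formula gives $\E K_r^{\otimes S}=T_r^{\otimes S}\Omega_S$. For $|S|\le n$, Lemma~\ref{lem:sym}(c) gives
\[
\Omega_S\ge(1-h_0/m)^n\,\Pi_S^{h_0}\ge e^{-2nh_0/m}\,\Pi_S^{h_0}.
\]
Hence the positive operator $\Xi_r=\sum_{S\subset[n]}H_r^{\otimes([n]\setminus S)}\otimes\big(T_r^{\otimes S}\Pi_S^{h_0}\big)$ satisfies
\[
\Xi_r\le e^{2nh_0/m}\,\E A_r^{\otimes n},\qquad\Xi_r\le\rho_r^{\otimes n},\qquad\Tr\Xi_r\ge1-4^{-h_0},
\]
the last bound by Lemma~\ref{lem:sym}(e). Let $Z=\prod_r(\Tr A_r)^n$. Taking tensor products and applying Cauchy--Schwarz, we get
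\begin{equation}\label{eq:dom}
\Tr(F\br^{\otimes n})\le4^{-6}+e^{2Nh_0/m}\,(\E Z^2)^{1/2}\big(\E\Tr(F\bs^{\otimes n})\big)^{1/2}.
\end{equation}

\emph{The normalization.} If $t_i$ are the eigenvalues of $T_r$, then $\Tr A_r-1=\sum_{i}\sum_{p\le m}(t_i/m)(|g_{ip}|^2-1)$ for independent standard complex Gaussians $g_{ip}$. We have $t_i\le1/m$, $\sum_it_i^2\le1/m$, and $\E e^{u(|g|^2-1)}\le e^{u^2}$ for $|u|\le1/2$. Therefore
\begin{equation}\label{eq:mgf}
\E e^{\theta(\Tr A_r-1)}\le e^{\theta^2/m^2}\qquad\text{for }|\theta|\le m^2/2 .
\end{equation}
Taking $\theta=2n$ gives $(\E Z^2)^{1/2}\le e^{2kn^2/m^2}\le e^{Nh_0/m}$.

\emph{The error of the low-rank input.} By \eqref{eq:mgf}, $|\Tr A_r-1|\le\eps$ outside an event of probability $2e^{-\eps^2m^2/4}$. Next apply \eqref{eq:gauss} to $B=(T_r/m)^{1/2}$, which has $\|B\|_2\le m^{-1/2}$ and $\|B\|\le1/m$. This gives $\|K_r\|_{(j)}=|BG_r|_j^2\le\eps$ outside an event of probability $e^{-c\eps^2m^2}$. Also $\|T_r\|_{(j)}\le j/m\le\eps$. When these bounds hold,
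\[
\|\sigma_r-\rho_r\|_{(j)}\le|\Tr A_r-1|+\|K_r\|_{(j)}+\|T_r\|_{(j)}\le3\eps .
\]
Since $m^2\ge n$, Lemma~\ref{lem:lowrank} now gives $\E\Tr(F\bs^{\otimes n})\le Cke^{-c\eps^2n}$, with $c$ and $C$ independent of $C_2$.

Substituting in \eqref{eq:dom}, and using $Nh_0/m\le\eps^2n/C_2$ and $\eps^2n\ge C_0k^5$, we obtain
\[
\Tr(F\br^{\otimes n})\le4^{-6}+\sqrt{Ck}\,\exp\Big(\frac{3\eps^2n}{C_2}-\frac{c\eps^2n}2\Big)\le\frac1{100}.
\]
Let $\hat{\br}$ be a point nearest to $\hat{\bm A}$ in a fixed finite $\eps$-net of $(\cS,\dist_j)$. Then $\dist_j(\hat{\br},\br)\le37\eps$ with probability at least $0.99$. Replacing $\eps$ by $\eps/37$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}

\begin{lem}\label{lem:mid}
If $\dist_j(\hat{\br},\br)\le\eps/4$, then the estimator \eqref{eq:est} satisfies
\[
|\hat\Phi-\Phi(\br)|\le\tfrac12\omega_\infty(\eps/j)+\omega_1(\eps).
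\]
\end{lem}

\begin{proof}
The set $\mathcal B$ contains a conjugate of $\br$. It therefore suffices to show that
\[
|\Phi(\bs)-\Phi(\bs')|\le\omega_\infty(\eps/j)+2\omega_1(\eps)\qquad\text{for }\bs,\bs'\in\mathcal B.
\]
We have $\|\sigma_r-\sigma'_r\|_{(j)}\le\eps/2$. Separating the $j$ eigenvalues of largest modulus, write $\sigma_r-\sigma_r'=X^+-X^-+X^0$, where $X^\pm\ge0$, $a^\pm:=\Tr X^\pm\le\eps/2$ and $\|X^0\|\le\eps/(2j)$. With $a=\max(a^+,a^-)$, the states
\[
\frac{\sigma_r+X^-+(a-a^-)I/d}{1+a}\qquad\text{and}\qquad\frac{\sigma'_r+X^++(a-a^+)I/d}{1+a}
\]
are within $2a\le\eps$ of $\sigma_r$ and $\sigma_r'$ in trace norm. Their difference is $(X^0-(\Tr X^0)I/d)/(1+a)$, which has operator norm at most $\eps/j$. The triangle inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the upper bound, let $j$ be the largest integer with $n\ge C_0k^5j^2(4/\eps)^8$. If $j\ge1$, apply Theorem~\ref{thm:learn} with accuracy $\eps/4$ and then Lemma~\ref{lem:mid}, noting that $\eps/j\le C_{k,\eps}/\sqrt n$. If $j=0$, then $C_{k,\eps}/\sqrt n\ge1$, and the best constant estimator has error $\omega_\infty(1)/2$.

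For the lower bound, suppose that some estimator has error at most $u$ with probability at least $2/3$ on every input. Let $\br,\bs,\tilde{\br},\tilde{\bs}$ be as in Theorem~\ref{thm:blind}. If $|\Phi(\tilde{\br})-\Phi(\tilde{\bs})|>2u$, then the event $|\hat\Phi-\Phi(\tilde{\br})|\le u$ has probability at least $2/3$ on every conjugate of $\tilde{\br}$ and at most $1/3$ on every conjugate of $\tilde{\bs}$. This contradicts $\TD_n(\tilde{\br},\tilde{\bs})\le1/100$. Hence $|\Phi(\br)-\Phi(\bs)|\le2u+2\omega_1(\eps)$. Now take the supremum over $\br$ and $\bs$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:copies}]
If $\sqrt n>C_{k,\eps}\,d_\Phi(u-\eta)$, then \eqref{eq:main} gives $R_n(\Phi)\le u$. If $R_n(\Phi)\le u$, then \eqref{eq:main} gives $\sqrt n\log^2n\ge c_{k,\eps}\,d_\Phi(u+\eta)$. The lower bound follows because either $n\ge d_\Phi(u+\eta)^2$ or $\log n\le2\log d_\Phi(u+\eta)$.
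\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
Let $j=\lceil\eps\sqrt n\log^2n/c_{1,\eps}\rceil$, so that $s\ge48j/\eps^2$. The empirical distribution $\hat p$ of $s$ samples from $p$ satisfies $\E\|\hat p-p\|_2^2\le1/s$. Viewing $p$ and $\hat p$ as diagonal states, Markov's inequality gives $\|\hat p-p\|_{(j)}\le\sqrt j\,\|\hat p-p\|_2\le\eps/4$ with probability at least $2/3$. By Lemma~\ref{lem:mid} and the lower bound in \eqref{eq:main},
\[
R_s^{\rm cl}(\Phi)\le\tfrac12\omega_\infty(\eps/j)+\omega_1(\eps)\le R_n(\Phi)+2\omega_1(\eps).\qedhere
\]
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:equiv}}\label{app:equiv}

The upper bound follows from tomography \cite{OW16,HHJWY}. For the lower bound, we show that there are far more well-separated orbits of pairs than there are approximate values of their low moments.

Let $m=\lfloor d/10\rfloor$ and $q=d-m$. Let $\mathcal V$ be the real space of pairs of traceless Hermitian $q\times q$ matrices. Its dimension is $2(q^2-1)\ge1.5d^2$ for large $d$. For $\bm X$ in $\mathcal K=\{\bm X\in\mathcal V:\|\bm X\|\le1\}$, define $\br^{\bm X}\in\cS$ by
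\[
\rho_r^{\bm X}=\frac1d\big((I_q+X_r)\oplus I_m\big).
\]
Let $\mathbb G$ be the Gaussian measure on $\mathcal V$ whose coordinates in a Hilbert--Schmidt orthonormal basis are independent and centered, with variance $1/(9q)$. The operator norm of each component tends to $2/3$ in probability, so $\mathbb G(\mathcal K)\ge1/2$ for large $d$. Bounding the density by its maximum shows that every Hilbert--Schmidt ball of radius $u\sqrt d$, with $u\le1/5$, has measure at most $(5u)^{1.5d^2}$.

\emph{Neighborhoods of orbits are small.} Fix $\bm X'\in\mathcal K$ and a small $\delta>0$. Suppose that $\bm X\in\mathcal K$ satisfies $\|\br^{\bm X}-U\br^{\bm X'}U^*\|_1\le\delta^2$ for some $U$. The inequality $\|\cdot\|_2^2\le\|\cdot\|\,\|\cdot\|_1$ gives
\[
\|X_r\oplus0-U(X_r'\oplus0)U^*\|_2\le\delta\sqrt{2d},\qquad r=1,2.
\]
The unitary group has a $\delta$-net in operator norm of size at most $(C/\delta)^{d^2}$ \cite{Sza}. Replacing $U$ by a point of the net adds at most $2\delta\sqrt d$ to each bound. Hence all such $\bm X$ lie in a union of $(C/\delta)^{d^2}$ balls of radius $5\delta\sqrt d$. Their total measure is at most
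\[
(C/\delta)^{d^2}(25\delta)^{1.5d^2}\le e^{-d^2},
\]
provided that $\delta$ is a small enough absolute constant.

\emph{Some moment cell is large.} Let $L=\lceil\log_2d\rceil$. There are at most $4d$ words of length at most $L$, and for each of them $|\mu_{I+\bm X}(w)|\le d2^L\le2d^2$. Partition $\mathcal K$ according to the integer parts of the real and imaginary parts of these moments. There are at most $(5d^2)^{8d}$ cells, so for large $d$ some cell has measure greater than $e^{-d^2}$. By the previous paragraph, it contains points $\bm X,\bm X'$ for which $\br=\br^{\bm X}$ and $\bs=\br^{\bm X'}$ satisfy $\min_U\|\br-U\bs U^*\|_1>\delta^2$.

The moments of $I+\bm X$ and $I+\bm X'$ differ by at most $2$ on words of length $\ell\le L$, and by at most $2d2^\ell\le2\cdot4^\ell$ on longer words. Thus $|\mu_{\br}(w)-\mu_{\bs}(w)|\le2(4/d)^{|w|}$ for all $w$. In Lemma~\ref{lem:compare}, with $\gamma=m/d$ and $N=2n$, we get
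\[
\Delta\le4\sum_{\ell\ge2}\Big(\frac{64n}{m^2}\Big)^\ell .
\]
If $n\le c_1d^2$ with $c_1\le\delta^2$ small enough, then $\Delta\le10^{-6}$ and $m\ge14\cdot2^{3/2}\sqrt n$. Lemma~\ref{lem:compare} gives $\TD_n(\br,\bs)\le1/100$. \qed

\end{document}
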